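# The dichromatic number of an oriented graph is O(Δ/log Δ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every digon-free digraph of maximum degree $\Delta$ can be partitioned into $O(\Delta/\log\Delta)$ acyclic sets. This was conjectured by Erdős and Neumann-Lara and is optimal up to the constant. We also prove bounds that are optimal up to triple-logarithmic factors in terms of the maximum out-degree, and in terms of the maximum geometric mean $\tilde\Delta$ of in- and out-degree. The previous bounds in all three parameters were linear.

## 1. Introduction

Digraphs are finite and loopless. An *oriented graph* is a digraph without digons (directed 2-cycles). A vertex set is *acyclic* if it induces no directed cycle. A *dicolouring* is a colouring whose colour classes are acyclic, and $\vec\chi(D)$ is the least number of colours in a dicolouring of $D$.

Adjacency, distance and the maximum degree $\Delta(D)$ refer to the underlying simple graph. Put
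$$\tilde\Delta(D)=\max_v\sqrt{d^+(v)d^-(v)},\qquad \Delta_{\min}(D)=\max_v\min\{d^+(v),d^-(v)\},$$
and let $\Delta^+(D)$ be the maximum out-degree. Logarithms are natural unless a base is shown.

### Previous results

Let $D$ be an oriented graph. Erdős and Neumann-Lara [3] conjectured that $\vec\chi(D)=O(\Delta/\log\Delta)$. McDiarmid and Mohar (see [7]) conjectured the same with $\tilde\Delta$ in place of $\Delta$.

- Harutyunyan and Mohar [7] proved $\vec\chi(D)\le(1-e^{-13})\tilde\Delta$ for large $\tilde\Delta$.
- Golowich [5] improved this to $\sqrt{2/3}\,\tilde\Delta+O(1)$.
- The best bounds we know of are due to Kawarabayashi and Picasarri-Arrieta [8]:
$$\vec\chi(D)\le \tfrac13\Delta+2,\qquad \vec\chi(D)\le\tfrac{\sqrt2}{2}\tilde\Delta+2.$$
- Harutyunyan, Kawarabayashi, Picasarri-Arrieta and Puig i Surroca [6] proved $\vec\chi(D)\le\Delta^+-1$ for large $\Delta^+$. The bound $(1-\varepsilon)\Delta^+$, and even $\Delta^+-2$, are listed as open in [9].

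### New results

**Theorem 1.** There is an absolute constant $C$ such that, for $\Delta\ge2$, every oriented graph $D$ with $\Delta(D)\le\Delta$ satisfies
$$\vec\chi(D)\le C\frac{\Delta}{\log\Delta}.$$

**Theorem 2.** There is an absolute constant $C$ such that the following hold for all sufficiently large $\delta$ and all oriented graphs $D$.

(a) If $\Delta_{\min}(D)\le\delta$, and in particular if $\Delta^+(D)\le\delta$, then
$$\vec\chi(D)\le C\,\frac{\delta\log\log\log\delta}{\log\delta}.$$

(b) If $\tilde\Delta(D)\le\delta$, then
$$\vec\chi(D)\le C\,\frac{\delta\sqrt{\log\log\log\delta}}{\log\delta}.$$

Theorem 1 is the Erdős–Neumann-Lara conjecture. It is tight up to $C$, since with high probability every acyclic set of a random $n$-vertex tournament has size $O(\log n)$.

Theorem 2(b) replaces the main theorem of [7] by a sublinear bound. It proves, for large $\tilde\Delta$, the conjecture $\vec\chi\le\lceil\tilde\Delta/2\rceil+1$ made there. Theorem 2(a) settles both problems quoted from [9].

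Theorem 1 gives the McDiarmid–Mohar conjecture when the in- and out-degree of each vertex are within a constant factor, for example for Eulerian digraphs. In general we obtain that conjecture only up to the factor $\sqrt{\log\log\log\tilde\Delta}$.

Both theorems follow from one statement. Call a digraph *$J$-oriented* if its vertices are partitioned into $J$ possibly empty *classes*, each inducing an oriented graph. Digons between classes are allowed.

**Theorem 3.** There is an absolute constant $C$ with the following property. Let $\Delta$ be sufficiently large, let $2\le J\le\frac12\log\Delta$, and let $D$ be $J$-oriented with $\Delta(D)\le\Delta$. Take a palette of at least $C\Delta\log J/\log\Delta$ colours, and forbid at most $\Delta/(8\log^2\Delta)$ of them at each vertex. Then $D$ has a dicolouring in which no vertex receives a forbidden colour.

### Outline and sources

Section 2 finds one large acyclic set by comparing partition functions. Section 3 turns this into a mixture of local random rules that selects every vertex with the right probability. Choosing a rule from the mixture is a global choice, so the Local Lemma does not yet apply. Section 4 replaces such a global choice by a few deterministic choices that vary slowly over the graph. Sections 5 and 6 finish the proofs.

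Several ingredients are borrowed.

- Identity (2) is the standard second-moment consequence of the Georgii–Nguyen–Zessin formula [11].
- The entropy estimate in Proposition 6 is in the spirit of Shearer [13].
- The truncation along decreasing paths in Section 3 is as in Nguyen and Onak [10].
- Passing from covers of small multiplicity to slowly varying weights in Lemma 9 is inspired by Ozawa [12]. The rounding there is Broder's min-hashing [2].
- The layering in Section 6 adapts a lemma of Fan, Lu and Chen [4].

We use the minimax theorem, the symmetric Local Lemma, and two standard inequalities.

- *Chernoff.* A sum of independent $[0,\lambda]$-valued variables with total mean $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/(8\lambda)}$.
- *Bounded differences.* If each of $k$ independent variables can change a function by at most $c$, then the function exceeds its mean by $x$ with probability at most $e^{-2x^2/(kc^2)}$.

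### Parameters

In Propositions 6, 7 and 10, $\Delta$ is a sufficiently large real number, $J$ is an integer with $2\le J\le\log\Delta$, and
$$\ell=\Delta^{1/40},\quad \lambda=\frac{\ell}{\Delta},\quad \gamma=6+\log J,\quad p=\frac{\log\ell}{4\gamma\Delta},\quad \rho=\frac p6,\quad R=\lceil e^2\ell\rceil. \tag{1}$$
Note that $p\Delta\le\log\ell$, and that $p\Delta\to\infty$ uniformly in $J$. In particular $\rho\ge1/\Delta$.

## 2. Large acyclic sets

A *particle system* consists of a finite set $\Omega$ of sites, activities $z_x\ge0$, and symmetric interactions $a_{xy}\in[0,1]$ with $a_{xx}=0$. A configuration $\eta\in\mathbb Z_{\ge0}^{\Omega}$ has $\eta_x$ particles at $x$ and has weight
$$W(\eta)=\prod_x\frac{z_x^{\eta_x}}{\eta_x!}\prod_{\{x,y\}}(1-a_{xy})^{\eta_x\eta_y},\qquad 0^0=1.$$
The partition function $Z=\sum_\eta W(\eta)$ is at most $\exp(\sum_x z_x)$. It is continuous, nondecreasing in the activities, and nonincreasing in the interactions. The *Gibbs measure* is $W/Z$.

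Put $\pi_x(\eta)=z_x\prod_y(1-a_{xy})^{\eta_y}$. Then $(\eta_x+1)W(\eta+1_x)=\pi_x(\eta)W(\eta)$. Hence, under the Gibbs measure, every function $F$ of polynomial growth satisfies
$$\mathbb E[(\eta_x-\pi_x)F(\eta)]=\mathbb E\big[\pi_x\,(F(\eta+1_x)-F(\eta))\big].$$
This gives $\mathbb E\eta_x=\mathbb E\pi_x$ and, by two applications, $\mathbb E[\eta_x\eta_y]=(1-a_{xy})\mathbb E[\pi_x\pi_y]$ for $x\ne y$. Taking $F=\eta_y-\pi_y$ gives
$$\mathbb E[(\eta_x-\pi_x)(\eta_y-\pi_y)]=\mathbf 1_{x=y}\,\mathbb E\pi_x+a_{xy}\,\mathbb E[\pi_x\pi_y]. \tag{2}$$

Let $H$ be a graph whose vertices are partitioned into $J\ge2$ parts. Write $Z_H(z;a,c)$ for the partition function on $V(H)$ with all activities $z$, interaction $a$ on edges inside a part, interaction $c$ on edges between parts, and interaction $0$ on non-edges.

The first lemma says that edges between parts can be forbidden outright at a small price.

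**Lemma 4.** For $z>0$ and $0<a<1$,
$$Z_H(z;a,a)\le Z_H\big(a^{-(J-1)/2}z;\ a^J,\ 1\big).$$

*Proof.* For $0\le s\le s_*=(J-1)\log(1/a)$, let
$$Z(s)=Z_H\big(ze^{s/2};\ ae^{-s},\ ae^{s/(J-1)}\big).$$
We must show $Z(0)\le Z(s_*)$.

Assign to the parts the vertices of a regular simplex centred at the origin. This gives unit vectors $f_x$ with $\langle f_x,f_y\rangle=1$ inside a part and $\langle f_x,f_y\rangle=-1/(J-1)$ between parts. Along our path, $\frac{d}{ds}a_{xy}=-\langle f_x,f_y\rangle a_{xy}$.

For $s<s_*$, differentiate termwise. With sums over ordered pairs, and using (2) in the last step,
$$
\begin{aligned}
2\frac{d}{ds}\log Z(s)
&=\sum_x\mathbb E\eta_x+\sum_{x\ne y}\langle f_x,f_y\rangle\frac{a_{xy}}{1-a_{xy}}\,\mathbb E[\eta_x\eta_y]\\
&=\sum_x\mathbb E\pi_x+\sum_{x\ne y}\langle f_x,f_y\rangle\, a_{xy}\,\mathbb E[\pi_x\pi_y]\\
&=\mathbb E\Big\|\sum_x(\eta_x-\pi_x)f_x\Big\|^2\ \ge\ 0.
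\end{aligned}
$$
Continuity at $s_*$ finishes the proof. ∎

Now let $D$ be $J$-oriented with vertex set $V$. For an integer $q\ge1$, $\mu>0$ and $0<\beta\le\infty$, define the *labelled system* on $V\times[q]$ as follows. Every site has activity $\mu/q$.

- If $u,v$ are adjacent and lie in different classes, then $a_{(u,i),(v,j)}=1$ for all labels $i,j$.
- If $u\to v$ is an arc inside a class, then $a_{(u,i),(v,j)}$ is $0$ for $i<j$, is $1-e^{-\beta}$ for $i=j$, and is $1$ for $i>j$.
- All other interactions are $0$.

Let $Y_q(\mu,\beta)$ be its partition function. A vertex is *occupied* if it carries a particle with some label.

When $\beta=\infty$, the occupied vertices of any configuration of positive weight form an acyclic set. Indeed, every arc between them lies inside a class, and labels strictly increase along it.

**Lemma 5.** For $6\le\beta<\infty$,
$$Y_q(\mu,\beta)\le Y_{2q}\big((1-e^{-\beta})^{-1/2}\mu,\ \beta+1\big).$$

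*Proof.* A *block* is the set of sites with a given class and label. We split the blocks one at a time. Splitting replaces the label, within its class, by two consecutive labels. Each has activity $(1-e^{-\beta})^{-1/2}z/2$, where $z=\mu/q$, and parameter $\beta+1$. It suffices to show that one split does not decrease the partition function.

Fix all particles outside the block. Interactions between different blocks are $0$ or $1$, so these particles simply exclude some vertices from the block. They exclude the same vertices for both new labels. Let $F$ be the oriented graph induced by the remaining vertices of the class. Before the split, the block contributes the factor
$$Z_{\rm old}=\sum_{\eta}\prod_{v\in V(F)}\frac{z^{\eta_v}}{\eta_v!}\,\exp\Big(-\beta\sum_{u\to v}\eta_u\eta_v\Big).$$

Let $H$ be the graph on $V(F)\times\{1,2\}$ that joins $(u,i)$ to $(v,j)$ whenever $u\to v$ and $i\ge j$. Its two parts are given by the second coordinate. Put $a=1-e^{-4\beta/3}$.

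Give each particle of $\eta$ an independent uniform label in $\{1,2\}$, and let $X_\eta$ count the pairs of particles that become adjacent in $H$. Since $F$ has no digons, $\mathbb EX_\eta=\frac34\sum_{u\to v}\eta_u\eta_v$. By Jensen's inequality,
$$Z_H(z/2;a,a)=\sum_\eta\prod_v\frac{z^{\eta_v}}{\eta_v!}\ \mathbb E\,e^{-(4\beta/3)X_\eta}\ \ge\ Z_{\rm old}.$$
Lemma 4 with two parts now gives $Z_{\rm old}\le Z_H(a^{-1/2}z/2;\,a^2,1)$.

Finally, $a\ge1-e^{-\beta}$ and $1-a^2\le2e^{-4\beta/3}\le e^{-\beta-1}$. By monotonicity, $Z_H(a^{-1/2}z/2;a^2,1)$ is at most the factor contributed by the two new blocks. ∎

**Proposition 6.** Let $D$ be $J$-oriented with $n$ vertices, and suppose its underlying graph $G$ has at most $\Delta n$ edges. Then for some $q$, under the Gibbs measure of the labelled system with $\mu=\lambda$ and $\beta=\infty$, the expected number of occupied vertices is at least $pn/2$.

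*Proof.* Put $a=1-e^{-\gamma}=1-e^{-6}/J$. If the $\eta_v$ are independent Poisson variables of mean $p$, then
$$Z_G(\lambda/2;a,a)=e^{pn}\,\mathbb E\Big[\Big(\frac{\lambda}{2p}\Big)^{\sum_v\eta_v}\exp\Big(-\gamma\sum_{uv\in E(G)}\eta_u\eta_v\Big)\Big].$$
We have $\lambda/(2p)\ge\ell^{3/4}$ and $\gamma p\Delta=\frac14\log\ell$. So Jensen's inequality gives
$$\log Z_G(\lambda/2;a,a)\ge pn+\tfrac12pn\log\ell.$$

Since $a^J\ge1-e^{-6}$, Lemma 4 gives
$$Z_G(\lambda/2;a,a)\le Y_1\big((1-e^{-6})^{-1/2}\lambda/2,\ 6\big).$$
Apply Lemma 5 $j$ times. As $(1-e^{-6})^{-1/2}\prod_{i\ge6}(1-e^{-i})^{-1/2}<2$, we obtain
$$Z_G(\lambda/2;a,a)\le Y_{2^j}(\lambda,6+j)\le Y_{2^j}(\lambda,\infty)+e^{-6-j}e^{\lambda n}.$$
Thus for $q=2^j$ with $j$ large enough, $Y=Y_q(\lambda,\infty)$ satisfies
$$\log Y\ge\tfrac12pn\log\ell. \tag{3}$$

Let $S$ be the random set of occupied vertices, and write $\mathbb E|S|=\alpha n$. For every $A\subseteq V$,
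$$Y\cdot\mathbb P(S=A)\le(e^\lambda-1)^{|A|}\le(2\lambda)^{|A|}.$$
By subadditivity and concavity, the entropy of $S$ is at most $n\alpha\log(e/\alpha)$. Taking logarithms in the last display and averaging over $A=S$ therefore gives
$$\log Y\le n\alpha\log(2e\lambda/\alpha).$$
The right side increases with $\alpha$ on $(0,2\lambda]$. If $\alpha\le p/2$, it is at most $\frac12pn\log\frac{4e\ell}{p\Delta}$. This contradicts (3), because $p\Delta>4e$. ∎

In particular, an oriented graph with $n$ vertices and at most $\Delta n$ arcs has an acyclic set of size $\Omega(n\log\Delta/\Delta)$. This is the order of magnitude conjectured by Aharoni, Berger and Kfir [1].

## 3. A mixture of local rules

Let $D$ be $J$-oriented with vertex set $V$ and $\Delta(D)\le\Delta$. Let $\xi=(\xi_v)_{v\in V}$ be independent and uniform on $[0,1]$. Call $v$ *active* if $\xi_v\le\lambda$.

A *rule* is a measurable map $\xi\mapsto S(\xi)\subseteq V$ with two properties:

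1. $S(\xi)$ is always an acyclic set of active vertices.
2. Whether $v\in S(\xi)$ depends only on the $\xi_u$ with $u$ at distance at most $R$ from $v$.

Write $\phi_v(S)=\mathbb P_\xi(v\in S(\xi))$. Then $0\le\phi_v(S)\le\lambda$.

**Proposition 7.** There is a finitely supported probability distribution on rules such that $\mathbb E_S\,\phi_v(S)\ge\rho$ for every $v\in V$.

*Proof.* We show that for all positive weights $(\omega_v)$, some rule satisfies
$$\sum_v\omega_v\phi_v(S)\ge\frac p5\sum_v\omega_v. \tag{4}$$
This suffices. If the proposition failed, we could separate the convex hull of the vectors $(\phi_v(S))_v$ from the orthant $\{y:y_v\ge\rho\text{ for all }v\}$. That would give a nonzero $\omega\ge0$ with $\sum\omega_v\phi_v(S)\le\frac p6\sum\omega_v$ for all rules. A small positive perturbation of $\omega$ would then contradict (4).

*Removing the weights.* Scale so that all $\omega_v\ge1$, and put $h(v)=\lfloor\log_2\omega_v\rfloor$. Define a digraph $D^*$ on the pairs $(v,s)$ with $s\in\{0,1\}^{h(v)}$. Put an arc $(u,s)\to(v,s')$ when $u\to v$ in $D$ and one of $s,s'$ is a prefix of the other, equality included. With the classes inherited from $D$, the digraph $D^*$ is $J$-oriented.

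It has $n^*=\sum_v2^{h(v)}\ge\frac12\sum_v\omega_v$ vertices. The number of edges of its underlying graph is
$$\sum_{uv}2^{\max\{h(u),h(v)\}}\le\sum_{uv}\big(2^{h(u)}+2^{h(v)}\big)\le\Delta n^*.$$
So Proposition 6 applies. Let $\eta$ be a sample of the Gibbs measure it provides for $D^*$, with label set $[q]$.

Let $\tau$ be an independent uniform binary string of length $\max_vh(v)$. Write $v_\tau=(v,s)$, where $s$ is the prefix of $\tau$ of length $h(v)$. The vertices $v_\tau$ induce a copy of $D$.

*Resampling this copy.* From $\xi_v$ generate a uniform time $t_v\in[0,1]$ and, independently of it, a vector $P_v$ of $q$ independent Poisson variables of mean $\lambda/q$. Since $\mathbb P(P_v\ne0)\le\lambda$, we can arrange that $P_v\ne0$ only when $v$ is active.

Starting from $\eta$, process the vertices of $D$ in order of time, breaking ties in a fixed way. To process $v$, first delete all particles at $v_\tau$. Then, for each label $i$, place $P_v(i)$ particles at $(v_\tau,i)$, unless that site has interaction $1$ with a particle that is present.

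This step samples the particles at $v_\tau$ from their conditional Gibbs law given all other particles. So, conditionally on $\tau$ and the times, the final configuration has the Gibbs law. Let $S_0$ be the set of $v$ for which $v_\tau$ is occupied at the end. It is an acyclic set of active vertices, and
$$\mathbb E\sum_{v\in S_0}\omega_v\ \ge\ \sum_v2^{h(v)}\,\mathbb P(v\in S_0)=\sum_{(v,s)}\mathbb P\big((v,s)\text{ is occupied in }\eta\big)\ \ge\ \frac{pn^*}2\ \ge\ \frac p4\sum_v\omega_v.$$

*Making the procedure local.* Call $v$ *deep* if the underlying graph of $D$ has a path $v=v_0,v_1,\dots,v_R$ such that every $P_{v_i}\ne0$ and each $v_{i+1}$ is processed before $v_i$. The probability of this is at most
$$\frac{\Delta^R\lambda^{R+1}}{(R+1)!}\le\Big(\frac{e\ell}{R}\Big)^R\le e^{-R}\le\frac p{20}.$$
Let $S$ be $S_0$ with the deep vertices removed.

For fixed $(\eta,\tau)$, the map $\xi\mapsto S$ is a rule. To see this, note that the outcome at $v$ is empty if $P_v=0$. Otherwise it is determined by $\eta$, by the variables at $v$ and its neighbours, and by the outcomes at earlier neighbours $u$ with $P_u\ne0$. If $v$ is not deep, this recursion reads only variables within distance $R$ of $v$. Those variables also determine whether $v$ is deep.

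Since $p/4-p/20=p/5$, some choice of $(\eta,\tau)$ gives (4). ∎

## 4. Replacing a global choice by slowly varying choices

This section does not involve digraphs. Let $\Sigma$ be a finite probability space, whose elements we call *seeds*. Each element $v$ of a finite set $V$ has a set $\Gamma_v\subseteq\Sigma$ of acceptable seeds.

A map $f:V\to\Sigma$ is *admissible* if $f(v)\in\Gamma_v$ for all $v$. It *covers* a tuple of elements of $V$ if it is constant on that tuple. The bounds below do not depend on $|V|$ or $|\Sigma|$.

**Lemma 8.** Let $t\ge2$ and $\Lambda\ge1$, and suppose $\mathbb P(\Gamma_v)\ge1-\frac1{2t}$ for all $v$. Let $\mathcal T\subseteq V^t$ be a family of tuples in which each $v$ occurs at most $\Lambda$ times in total, counted with multiplicity. Then there are at most $16t(4t\log\Lambda+1)$ admissible maps such that every tuple of $\mathcal T$ is covered by one of them.

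*Proof.* For $T=(v_1,\dots,v_t)$ and $x\in\mathbb R_{\ge0}^V$, write $x^T=\prod_jx_{v_j}^{1/t}$. Let $\nu_T(v)$ be the multiplicity of $v$ in $T$. Define
$$\kappa(\mathcal T)=\max\Big\{t\sum_{T\in\mathcal T}x^T:\ x\ge0,\ \sum_vx_v=1\Big\}.$$
The objective is homogeneous of degree one. The AM–GM inequality gives $\kappa(\mathcal T)\le\Lambda$. Every nonempty family has $\kappa\ge1$, as one sees by taking $x=\nu_T/t$ for one of its tuples.

It therefore suffices to prove the following claim and apply it at most $\lfloor4t\log\Lambda\rfloor+1$ times.

**Claim.** For every nonempty family $\mathcal T$ there are $s=16t$ admissible maps such that the family $\mathcal T'$ of uncovered tuples has $\kappa(\mathcal T')\le(1-\frac1{4t})\kappa(\mathcal T)$.

Write $\kappa=\kappa(\mathcal T)$. We first find a strictly positive vector $x$ with
$$\sum_{T\in\mathcal T}\nu_T(v)\,x^T\le\kappa x_v\qquad\text{for all }v. \tag{5}$$
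Regard $\mathcal T$ as a hypergraph, and take a maximiser on each connected component separately. Each maximiser is strictly positive on its component. Otherwise some tuple has both zero and nonzero coordinates. Raising all zero coordinates to $\varepsilon$ then increases the objective by $\Omega(\varepsilon^{1-1/t})$ and $\sum x_v$ by only $O(\varepsilon)$, a contradiction.

By Lagrange multipliers, the left side of (5) equals $\kappa_0x_v$ on the component, for some constant $\kappa_0$. Summing over $v$ shows that $\kappa_0$ is the maximum for that component, so $\kappa_0\le\kappa$. Set $x_v=1$ for elements in no tuple. This proves (5).

Give each tuple $T$ the weight $x^T$. Choose admissible maps $f_1,\dots,f_s$ that maximise the total weight of covered tuples. We show that for every $U\subseteq V$,
$$\sum_{T\in\mathcal T',\ T\in U^t}x^T\le\frac{2\kappa}s\sum_{v\in U}x_v. \tag{6}$$
Choose a uniform $i\in[s]$ and an independent random seed $\sigma$. Redefine $f_i(v)=\sigma$ for all $v\in U$ with $\sigma\in\Gamma_v$. The map remains admissible.

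Each uncovered tuple inside $U$ becomes covered with probability at least $1/2$. A covered tuple can become uncovered only if it meets $U$, and then with probability at most $1/s$. By (5), the tuples meeting $U$ have total weight at most $\kappa\sum_{v\in U}x_v$. By maximality, the expected gain is at most the expected loss. This is (6).

Now let $y\in\mathbb R^V_{\ge0}$. Integrating (6) over the sets $U=\{v:y_v>u\}$, for $u>0$, gives
$$\sum_{T\in\mathcal T'}x^T\min_{v\in T}y_v\le\frac{2\kappa}s\sum_vx_vy_v.$$
For a tuple $T$, multiply a smallest of its $t$ values of $y$ by $2$ and the others by $2^{-1/(t-1)}$. The product is unchanged, so AM–GM gives
$$t\,y^T\le2\min_{v\in T}y_v+2^{-1/(t-1)}\sum_v\nu_T(v)y_v.$$
Combine the last two displays with (5) and $2^{-1/(t-1)}\le1-\frac1{2t}$. The result is
$$t\sum_{T\in\mathcal T'}x^Ty^T\le\Big(\frac4s+1-\frac1{2t}\Big)\kappa\sum_vx_vy_v=\Big(1-\frac1{4t}\Big)\kappa\sum_vx_vy_v.$$
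Every nonnegative vector has the form $(x_vy_v)_v$, so the claim follows. ∎

**Lemma 9.** Let $r$ be a sufficiently large integer, and let $G$ be a graph on $V$ with maximum degree at most $e^r$. Suppose $\mathbb P(\Gamma_v)\ge1-\frac1{2r^3}$ for all $v$. Then there are $m=r^{13}$ admissible maps $g_1,\dots,g_m$ such that, for every edge $uv$,
$$|\{j:g_j(u)\ne g_j(v)\}|\le m/r.$$

*Proof.* We may assume that $G$ has no isolated vertices. Put $t=r^3$ and $\zeta=1/(8r)$.

Apply Lemma 8 to the family of all walks with $t$ vertices, taking $\Lambda=te^{rt}$. We get admissible maps $f_1,\dots,f_M$, with $M=O(r^{10})$, that cover all these walks. For an edge $uv$, let $I_{uv}=\{i:f_i(u)=f_i(v)\}$.

*Step 1: weights.* We find, for each vertex $v$, a probability vector $(\theta_i(v))_{i\in[M]}$ such that
$$\sum_{i\in I_{uv}}\min\{\theta_i(u),\theta_i(v)\}\ge1-\zeta\qquad\text{for every edge }uv. \tag{7}$$

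For a probability vector $y=(y_i(v))$ on $[M]\times V$, put $\bar y(v)=\sum_iy_i(v)$ and
$$F_{uv}(y)=2\sum_{i\in I_{uv}}\sqrt{y_i(u)y_i(v)}-\Big(1-\frac{\zeta^2}2\Big)\big(\bar y(u)+\bar y(v)\big).$$
Each $F_{uv}$ is continuous and concave.

Let $w$ be any probability distribution on the edges, and put $\pi(v)=\frac12\sum_uw_{uv}$. On the support of $\pi$, consider the reversible random walk with transition matrix $P(u,v)=w_{uv}/(2\pi(u))$. Let $P_i$ be obtained from $P$ by setting to zero the entries with $f_i(u)\ne f_i(v)$.

The probability that $f_i$ covers the stationary walk with $t$ vertices is $\langle1,P_i^{t-1}1\rangle_\pi$. Every walk is covered, so some $i$ satisfies
$$\|P_i\|\ge M^{-1/(t-1)}\ge1-O(r^{-3}\log r)>1-\zeta^2/2.$$

The operator $P_i$ is self-adjoint on $L^2(\pi)$ and has nonnegative entries. So there is $\psi\ge0$, which we extend by zero off the support of $\pi$, with
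$$\sum_{uv:\ i\in I_{uv}}w_{uv}\psi(u)\psi(v)=\|P_i\|,\qquad \frac12\sum_{uv}w_{uv}\big(\psi(u)^2+\psi(v)^2\big)=1.$$
Take $y_i$ proportional to $\psi^2$ and all other $y_j$ equal to zero. Then $\sum_{uv}w_{uv}F_{uv}(y)>0$.

Since $w$ was arbitrary, the minimax theorem gives a single $y$ with $F_{uv}(y)>0$ for every edge. In particular every $\bar y(v)$ is positive. Set $\theta_i(v)=y_i(v)/\bar y(v)$. By AM–GM,
$$\sum_{i\in I_{uv}}\sqrt{\theta_i(u)\theta_i(v)}\ge1-\zeta^2/2.$$
Let $b$ be the left side of (7). The corresponding sum of maxima is at most $2-b$. By Cauchy–Schwarz,
$$(1-\zeta^2/2)^2\le b(2-b)=1-(1-b)^2.$$
Thus $1-b\le\zeta$, which is (7).

*Step 2: rounding.* Put $Q=8rM$ and
$$B_v=\{(i,a)\in[M]\times[Q]:a\le\lceil Q\theta_i(v)\rceil\},\qquad C_{uv}=B_u\cap B_v\cap(I_{uv}\times[Q]).$$
Then $|B_v|\le(1+\zeta)Q$, and (7) gives $|C_{uv}|\ge(1-\zeta)Q$. Hence $|B_u\cup B_v|\le(1+3\zeta)Q$.

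Take a uniformly random linear order on $[M]\times[Q]$. Define $g(v)=f_i(v)$, where $(i,a)$ is the first element of $B_v$. The map $g$ is admissible. If the first element of $B_u\cup B_v$ lies in $C_{uv}$, then $g(u)=g(v)$. This event fails with probability at most $4\zeta=1/(2r)$.

The event is specified by the triple $(B_u,B_v,I_{uv})$, and the number of possible triples is at most
$$(Q+1)^{2M}2^M=\exp(O(r^{10}\log r)).$$
Take $m$ independent orders. For a fixed triple, the event fails for more than $m/r$ of them with probability at most $e^{-m/(2r^2)}=e^{-r^{11}/2}$. A union bound over the triples finishes the proof. ∎

## 5. Proofs of Theorems 3 and 1

In addition to (1), put
$$r=\lceil32\ell^2\rceil,\qquad m=r^{13},\qquad b=\Big\lceil\frac{32}{\rho m}\Big\rceil,\qquad k=k(\Delta,J)=mb.$$
Since $m=O(\Delta^{26/40})$, there is an absolute constant $C_1$ such that, for large $\Delta$,
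$$\frac{\Delta}{\log\Delta}\le\frac{32}\rho\le k\le C_1\frac{\Delta\log J}{\log\Delta}\le\Delta. \tag{8}$$

**Proposition 10.** Let $D$ be $J$-oriented with $\Delta(D)\le\Delta$. Take a palette of $k$ colours, of which at most $k/8$ are forbidden at each vertex. Then some induced subdigraph of $D$ has a dicolouring that avoids the forbidden colours and leaves every vertex of $D$ with at most $\Delta/2$ uncoloured neighbours.

*Proof.* Divide the palette into $m$ groups $K_1,\dots,K_m$ of size $b$. Let $A_{v,j}$ be the set of colours of $K_j$ allowed at $v$. Call $j$ *open for $v$* if $|A_{v,j}|\ge b/2$. For each vertex, at most $m/4$ indices are not open.

*Choosing the rules.* A seed is a tuple $\sigma=(\sigma_c)$ of $k$ rules, one for each colour, drawn independently from the distribution of Proposition 7. Let $\Gamma_v$ be the set of seeds such that
$$\sum_{c\in A_{v,j}}\phi_v(\sigma_c)\ge\frac{b\rho}4\qquad\text{for every }j\text{ open for }v. \tag{9}$$
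Each of these sums has independent terms in $[0,\lambda]$ and mean at least $b\rho/2$. Also $b\rho/\lambda\ge32/(m\lambda)=\Omega(\ell^{13})$. By Chernoff's inequality,
$$1-\mathbb P(\Gamma_v)\le m\,e^{-b\rho/(16\lambda)}\le\frac1{2r^3}.$$
Since $\Delta\le e^r$, Lemma 9 applies. Fix the admissible maps $g_1,\dots,g_m$ that it provides.

*The colour classes.* For each colour $c$, take an independent copy $\xi^c$ of $\xi$. For $c\in K_j$, let $X_c$ be the set of vertices $v$ such that:

1. $c$ is allowed at $v$;
2. $v\in\sigma_c(\xi^c)$, where $\sigma=g_j(v)$;
3. no neighbour $u$ of $v$ with $g_j(u)\ne g_j(v)$ is active in $\xi^c$.

All vertices of $X_c$ are active in $\xi^c$. By condition 3, $g_j$ is constant on each connected component of $D[X_c]$. By condition 2, each component lies in the output of a single rule. So $X_c$ is acyclic. Give each vertex of $\bigcup_cX_c$ the first colour whose set contains it.

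*Each vertex is likely to be coloured.* Fix $v$, and let $n_j$ be the number of neighbours $u$ with $g_j(u)\ne g_j(v)$. Lemma 9 gives $\sum_jn_j\le\Delta m/r$. Hence at least $m/2$ indices $j$ are open for $v$ and have $n_j\le4\Delta/r$.

For such a $j$ and $c\in K_j$, the probability that condition 2 holds while condition 3 fails is at most
$$\lambda^2n_j\le\frac{4\ell^2}{r\Delta}\le\frac1{8\Delta}\le\frac\rho8.$$
Together with (9), this gives
$$\sum_c\mathbb P(v\in X_c)\ge\frac m2\Big(\frac{b\rho}4-\frac{b\rho}8\Big)=\frac{k\rho}{16}\ge2.$$
The sets $X_c$ are independent, so $v$ is uncoloured with probability at most $e^{-2}$.

*Concentration.* Fix a vertex $w$ with neighbourhood $N(w)$. Put $X'_c=X_c\cap N(w)$ if at most $6\ell$ vertices of $N(w)$ are active in $\xi^c$, and put $X'_c=\varnothing$ otherwise. The number of active neighbours is binomial with mean at most $\ell$, so the second case has probability at most $2^{-6\ell}$.

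Let $U_w=|N(w)\setminus\bigcup_cX'_c|$. This is an upper bound on the number of uncoloured neighbours of $w$, and
$$\mathbb EU_w\le\Delta\big(e^{-2}+k2^{-6\ell}\big)\le\Delta/4.$$
Changing one of the $k$ independent vectors $\xi^c$ changes $U_w$ by at most $6\ell$. By bounded differences and $k\le\Delta$,
$$\mathbb P(U_w>\Delta/2)\le\exp\Big(-\frac{\Delta}{288\,\ell^2}\Big)=\exp(-\ell^{38}/288).$$

This event depends only on the variables $\xi_u^c$ with $u$ within distance $R+1$ of $w$. It is therefore mutually independent of all but at most $\Delta^{2R+3}=\exp(O(\ell\log\ell))$ of the other such events. By the Local Lemma, with positive probability none of them occurs. ∎

**Proof of Theorem 3.** Put $\Delta_i=2^{-i}\Delta$. For $i=0,1,\dots$, as long as $\Delta_i>\Delta/\log\Delta$, apply Proposition 10 with parameter $\Delta_i$ to the subdigraph induced by the uncoloured vertices. Use $k(\Delta_i,J)$ new colours from the palette each time.

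The hypotheses hold at each step. The maximum degree is at most $\Delta_i$ by the previous step. We have $J\le\frac12\log\Delta\le\log\Delta_i$. By (8), $k(\Delta_i,J)/8\ge\Delta/(8\log^2\Delta)$.

These rounds use at most
$$\sum_iC_1\frac{\Delta_i\log J}{\log\Delta_i}\le4C_1\frac{\Delta\log J}{\log\Delta}$$
colours. The remaining vertices induce a digraph of maximum degree at most $\Delta/\log\Delta$. Colour its underlying graph properly and greedily, avoiding forbidden colours, with $\lfloor2\Delta/\log\Delta\rfloor+1$ further colours. ∎

**Proof of Theorem 1.** For large $\Delta$, apply Theorem 3 with $J=2$ and no forbidden colours. For bounded $\Delta$, use $\vec\chi(D)\le\Delta+1$ and enlarge $C$. ∎

## 6. Proof of Theorem 2

**(a)** Split the vertices into those of out-degree at most $\delta$ and the rest, which have in-degree at most $\delta$. Reversing all arcs preserves $\vec\chi$. So, at the cost of a factor $2$, we may assume $\Delta^+(D)\le\delta$.

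*Levels.* Let $w_j(v)$ be the number of directed walks of length $j$ ending at $v$, and put
$$x_v=\sum_{j\ge0}(2\delta)^{-j}w_j(v).$$
The series converges because $w_j(v)\le|V|\delta^j$. We have $x_v\ge1$ and $\sum_{u\to v}x_u=2\delta(x_v-1)$.

Define the *level* of $v$ as $h(v)=\lfloor\log_2x_v\rfloor$. Then for every $j\ge0$,
$$|\{u:\ u\to v,\ h(u)\ge h(v)+j\}|\le4\delta\,2^{-j}. \tag{10}$$

*Windows.* Put $\Delta=5\delta$ and $J=\lceil\log_2(8\log^2\Delta)\rceil$. For large $\delta$ we have $2\le J\le\frac12\log\Delta$. Let
$$W_i=\{v:iJ\le h(v)<(i+1)J\}.$$
Form a digraph $D_i$ from $D[W_i]$ as follows. Keep the arcs inside a level, delete the arcs that go to a higher level, and replace each arc that goes to a lower level by a digon. Then $D_i$ is $J$-oriented, with the levels as classes. By (10) with $j=0$, its maximum degree is at most $\delta+4\delta=\Delta$.

*Colouring.* Take two disjoint palettes of the size required by Theorem 3, one for even $i$ and one for odd $i$. Colour the digraphs $D_i$ in decreasing order of $i$.

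At $v\in W_i$, forbid the colours of its in-neighbours in $\bigcup_{i'\ge i+2}W_{i'}$. By (10), there are at most $4\delta2^{-J}\le\Delta/(8\log^2\Delta)$ such in-neighbours. So Theorem 3 applies to $D_i$.

No monochromatic arc of $D$ goes to a lower level. Inside a window this is ensured by the digons, between consecutive windows by the disjoint palettes, and otherwise by the forbidden colours. A monochromatic directed cycle would therefore lie in a single level. It would then be a monochromatic directed cycle of some $D_i$, which is impossible.

The number of colours used is $O(\Delta\log J/\log\Delta)=O(\delta\log\log\log\delta/\log\delta)$.

**(b)** Put $K=\sqrt{\log\log\log\delta}$, and let $V_1$ be the set of vertices with $\min\{d^+(v),d^-(v)\}\le\delta/K$. By (a),
$$\vec\chi(D[V_1])=O\Big(\frac\delta K\cdot\frac{K^2}{\log\delta}\Big)=O\Big(\frac{K\delta}{\log\delta}\Big).$$
Every other vertex has $\max\{d^+(v),d^-(v)\}\le K\delta$, because $d^+(v)d^-(v)\le\delta^2$. Hence $\Delta(D-V_1)\le2K\delta$, and Theorem 1 gives $\vec\chi(D-V_1)=O(K\delta/\log\delta)$. Adding the two bounds proves (b). ∎
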